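\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\E}{\mathbb E}
\newcommand{\Si}{\mathbb S}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathsf m}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Finite size corrections in the bulk for sparse Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How fast do local eigenvalue statistics approach their universal limit when there is no exact formula for the eigenvalue distribution? We answer this for the adjacency matrix of the Erd\H{o}s--R\'enyi graph on $N$ vertices, with mean degree $d$ between $N^\delta$ and $N^{1-\delta}$. With the semicircle scaling the error is generically of order $1/d$. We prove that unfolding by the mean density of states reduces it to $O(1/(Nd))$, for smooth local statistics at any fixed nonzero bulk energy. Apart from two exceptional energies, this rate is optimal. The correction is identified up to $O(N^{-2})$. It is a multiple of the second derivative of the limit law with respect to its density, which is the form known for the circular ensembles, with the opposite sign.
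\end{abstract}
\maketitle

\section{Introduction}

The limit laws of random matrix theory hold even when almost all entries of the matrix vanish. Let $A$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph on $N$ vertices with edge probability $p$. Fix $\delta>0$, suppose that $N^\delta\le Np\le N^{1-\delta}$, and put
\[
d=Np(1-p),\qquad M=(A+p\mathbb I)/\sqrt d .
\]
The eigenvalues $\lambda_j$ of $M$ have the limiting density $\rho(\lambda)=\sqrt{4-\lambda^2}/2\pi$. To probe them locally we use statistics of a point configuration $\{x_j\}$ of the form
\begin{equation}\label{G}
G(\{x_j\})=\Phi\Big(\sum_j g_1(x_j),\dots,\sum_j g_r(x_j)\Big),
\end{equation}
where $g_a\in C_c^\infty(\mathbb R)$, and $\Phi$ is smooth with each derivative of polynomial growth. Write $\Si$ for expectation in the bulk limit $\{\xi_j\}$ of the Gaussian orthogonal ensemble (GOE), normalised to unit density. Then for $|E|<2$,
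\begin{equation}\label{limit}
\lim_{N\to\infty}\E\, G\big(\{N\rho(E)(\lambda_j-E)\}\big)=\Si[G].
\end{equation}
Versions averaged over $E$ were obtained in \cite{EKYY2,HLY}, and the one at fixed energy in \cite{LSY}; see \cite{BH,HK} for recent approaches to this subject. Our concern is the size and form of the error in \eqref{limit}, and how far a better choice of scaling can reduce it.

For exactly solvable ensembles such questions have a developed theory. The bulk correction for the circular ensembles is of order $N^{-2}$, and has been used to interpret data on the Riemann zeros \cite{BBLM,BFM}. Forrester and Shen \cite{FS} showed for the classical values of $\beta$ that it is a second derivative of the limit law. Thus the two-point function $R_2(s)$ receives the correction $-(s^2R_2(s))''/(6\beta N^2)$. A term of this shape had been predicted for disordered conductors by Kravtsov and Mirlin \cite{KM}. At the hard edge of the Laguerre ensembles there is a correction of order $1/N$ \cite{EGP}, but it can be absorbed into the scaling variable. This was observed by Bornemann \cite{Bo} for $\beta=2$, and extended to general $\beta$ by Forrester and Trinh \cite{FT}. The latter authors proposed a weak universality, according to which the optimally tuned rate does not depend on the ensemble. They also pointed out that the bulk of a Hermitian ensemble is more awkward, as there the corrections are not translation invariant.

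Much less is known in the bulk for matrices with independent non-Gaussian entries. For Wigner matrices whose entries take sufficiently many values, Zhang \cite{Zh} obtained the rate $N^{-1/2+\epsilon}$ for a single gap in Kolmogorov distance, and conjectured the rate $N^{-1+\epsilon}$. For sparse graphs we know of no bound better than $N^{-c}$ with a small unspecified $c$.

We will show that the optimal scaling for sparse graphs is the unfolding by the mean density of states. Fix an even function $h\ge0$ in $C_c^\infty(\mathbb R)$ with integral one, and set
\begin{equation}\label{unf}
\rho_N(\lambda)=\E\sum_j h\big(N(\lambda_j-\lambda)\big),\qquad x_j=N\int_E^{\lambda_j}\rho_N(\lambda)\,d\lambda .
\end{equation}
Our main result, Theorem \ref{T}, is that for $0<|E|<2$ and every statistic \eqref{G},
\begin{equation}\label{main}
\E\,G(\{x_j\})=\Si[G]+\alpha_N(E)\,\frac{d^2}{dt^2}\,\Si\big[G(\{\xi_j/t\})\big]\Big|_{t=1}+O\Big(\frac1{N^2}\Big),
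\end{equation}
where the number $\alpha_N(E)$ does not depend on $G$, and
\begin{equation}\label{alpha}
\alpha_N(E)=\frac1{Nd}\Big(\frac{2-E^2}{4-E^2}\Big)^2+O\Big(\frac1{Nd^{3/2}}+\frac1{N^2}\Big).
\end{equation}
So for every polynomially growing degree in our range, the convergence is faster than $1/N$. The optimal rate depends on the sparsity. What is universal is the functional form of the correction: for the two-point function \eqref{main} gives $\alpha_N(s^2R_2(s))''$.

The proof follows an interpolation from the GOE to the graph. In Section \ref{S2} the cumulant expansion expresses the derivative along the interpolation as a differential operator in the matrix entries. In Section \ref{S3} we show that this operator can be replaced, to any polynomial accuracy, by a rotationally invariant one. The reason is that an infinitesimal rotation of two coordinates affects essentially only two rows and columns, while the Casimir operator of the rotation group has a spectral gap of order $N$. In Section \ref{S4} the invariant operator is reduced to a polynomial in vector fields acting on the eigenvalues. Section \ref{S5} supplies the Gaussian initial data, and in Section \ref{S6} the resulting evolution equation is solved.

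Several ingredients have well known antecedents. The cumulant expansion goes back to \cite{KKP}, and the interpolation is that of \cite{KY}. Infinitesimal rotations appear in Stein's method \cite{CM}. Microscopic loop equations were used in \cite{BH} to identify limit laws, and changes of variables were used in \cite{Sh} to compare invariant ensembles. That the bulk eigenvalues of a sparse graph fluctuate collectively with the number of edges was shown by He \cite{He}. Apart from classical facts about the orthogonal group and the GOE, our only input is the local semicircle law.

\section{Expansion in the matrix entries}\label{S2}

\subsection{Observables and vector fields}
Throughout,
\[
q=\sqrt d,\qquad \kappa=N/d,\qquad \varepsilon=1/q+d/N,
\]
so that $\varepsilon\le N^{-c}$ for some $c>0$. We write $Z\prec a$ if $\mathbb P(|Z|>N^\epsilon a)=O(N^{-\nu})$ for all $\epsilon,\nu>0$.

An \emph{observable centred at $E$} is a function of a real symmetric matrix $M$ of the form
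\[
F(M)=\Phi\big(\Tr g_1(Y),\dots,\Tr g_r(Y)\big),\qquad Y=N(M-E).
\]
We regard it also as a function of the set of eigenvalues. A family of observables, which may depend on $N$, is \emph{bounded} if the following hold: $r$ is bounded; the $g_a$ have a common compact support and each of their derivatives is uniformly bounded; each derivative of $\Phi$ is bounded by a fixed polynomial; and the centres lie in a compact subset of $(-2,2)$. All estimates below are uniform over bounded families.

For smooth $\psi$ introduce the vector fields
\[
L_\psi=\frac1N\sum_j\psi(\lambda_j)\frac{\partial}{\partial\lambda_j},\qquad \Lambda=L_\psi\big|_{\psi(\lambda)=\lambda}.
\]
A \emph{word} of length $k\ge1$ is a product $L_{\psi_1}\cdots L_{\psi_k}$. A \emph{bounded combination} of words has a bounded number of terms, bounded lengths and coefficients, and functions $\psi_i$ that are locally bounded in $C^\infty$. We also allow averages of these over a parameter. Such operators preserve bounded families. So does the substitution $(F\circ\phi)(M)=F(\phi(M))$, for $\phi$ increasing, locally bounded in $C^\infty$ and with $\phi'\ge c$, provided the centres stay in the bulk. The two operations are related by
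\begin{equation}\label{conj}
(L_\psi F)\circ\phi=L_{(\psi\circ\phi)/\phi'}(F\circ\phi).
\end{equation}

\subsection{Interpolation and a priori bounds}
Let $e_1,\dots,e_N$ be the standard basis and $e=N^{-1/2}\sum_ie_i$. Then $M=H+fee^T$, where $f=Np/q\asymp q$. The matrix $H$ has zero diagonal, and independent centred entries above it, with variance $1/N$ and modulus at most $1/q$. Let $W$ be an independent GOE matrix, with density proportional to $\exp(-N\Tr W^2/4)$.

For $s\in[0,1]$ form the symmetric matrix $H_s$ by choosing, independently for each $i\le j$, the entry $H_{ij}$ with probability $s$ and $W_{ij}$ otherwise. Write $\E_s$ for expectation with $M=H_s+fee^T$. We will also need the \emph{Gaussian family} $M=W+f'ee^T$, $f'\ge f$.

The local semicircle law we use is the following. Let $H$ be symmetric with independent centred entries, of variance $1/N$ off the diagonal and $O(1/N)$ on it, such that $\E|H_{ij}|^k\le C_k/(Nq^{k-2})$. Let $f=0$ or $f\asymp q$. Then $R(z)=(H+fee^T-z)^{-1}$ satisfies
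\begin{equation}\label{ll}
\max_{i,j}|R_{ij}(z)-m_{\rm sc}(z)\delta_{ij}|\prec q^{-1}+(N\eta)^{-1/2}
\end{equation}
for $z=E+i\eta$, $|E|\le3$, $N^{-1+\epsilon}\le\eta\le1$. Here $m_{\rm sc}$ is the Stieltjes transform of $\rho$. This is \cite[Theorems 2.8 and 2.9]{EKYY1}; see \cite{HHW} for the formulation with this freedom in the diagonal.

Let $D$ be the symmetric matrix of derivatives $D_{ij}=\frac12(1+\delta_{ij})\,\partial/\partial M_{ij}$, and let $D^\gamma$ denote a monomial in its entries.

\begin{lemma}\label{L1}
Let $M=H_s+fee^T$, or let $M$ belong to the Gaussian family. For $g\in C_c^\infty(\mathbb R)$, $E$ in the bulk and fixed $\gamma$,
\[
D^\gamma g(Y)_{ij}\prec 1/N .
\]
In the first case the bound also holds for the supremum over all values in $[-2/q,2/q]$ of any one entry of $H_s$. Moreover $D^\gamma g(Y)_{ij}=O(N^C)$ for all matrices $M$.
\end{lemma}

\begin{proof}
Put $\Gamma(z)=\max(1,\max_{i,j}|R_{ij}(z)|)$, with $R$ the resolvent of $M$. At $\eta=N^{-1+\epsilon}$ we have $\Gamma\le C$ with probability $1-O(N^{-\nu})$, simultaneously for all $E$ in a compact bulk interval. In the first case this is \eqref{ll}. In the second, let $R^0$ be the resolvent of $W$. By \eqref{ll} and orthogonal invariance, $|e_i^TR^0e|\le C$ and $\operatorname{Im}e^TR^0e\ge c$. The bound then follows from
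\[
R=R^0-R^0ee^TR^0/(1/f'+e^TR^0e).
\]
Since $\Gamma(E+i\eta/K)\le K\Gamma(E+i\eta)$ for $K\ge1$ \cite[Lemma 10.2]{BK}, we get $\Gamma(E+i/N)\prec1$. By the resolvent identity this persists when an entry is changed by $O(1/q)$. Applying the same inequality again gives $\Gamma(E+w/N)\prec1/|\operatorname{Im}w|$, simultaneously for bounded $w$.

Now use the Helffer--Sj\"ostrand formula
\[
g(Y)=\frac1{\pi N}\int\bar\partial\tilde g(w)\,R(E+w/N)\,d^2w,
\]
with $\tilde g$ a compactly supported extension of $g$ such that $|\bar\partial\tilde g(w)|\le C|\operatorname{Im}w|^{|\gamma|+1}$. As $D^\gamma R_{ij}$ is a sum of products of $|\gamma|+1$ entries of $R$, the stated bounds follow. For the deterministic one, use $\|R\|\le N/|\operatorname{Im}w|$.
\end{proof}

Call a matrix valued function $X(M)$ \emph{regular} if $X(OMO^T)=OX(M)O^T$ for all orthogonal $O$, and its entries satisfy the bounds of Lemma \ref{L1}. Put $Q=2D/N$. For an observable $F$ and a polynomial $\psi$, the chain rule shows that $N^{-1}F\,\mathbb I$ and
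\begin{equation}\label{X}
X=\psi(M)\,QF=2\sum_a(\partial_a\Phi)\,\psi(M)g_a'(Y)
\end{equation}
are regular. In the latter case $\Tr X=2L_\psi F$.

\subsection{The cumulant expansion}
Let $K$ be a symmetric matrix of commuting indeterminates. We write $\partial_{ij}$ and $\nabla=(\partial_{ij})$ for the analogues of $D_{ij}$ and $D$ in the variable $K$, and use the letter $Q$ also for $2K/N$. If $u(K)$ is a matrix of polynomials, let $\|u\|$ be $1/N$ times the sum of the moduli of all coefficients of all its entries. A scalar polynomial $u$ is identified with $u\mathbb I$, so its norm is the sum of the moduli of its coefficients. For regular $X$ define
\[
\omega_X(u)=\E\Tr\big(u(D)X\big).
\]
By Lemma \ref{L1}, $|\omega_X(u)|\le C_kN\|u\|$ for $u$ of degree $k$. This crude bound will suffice.

Call a formal series $u=\sum_ku^{(k)}$, with $u^{(k)}$ homogeneous of degree $k$, \emph{admissible} if $\|u^{(k)}\|\le C_kN^Cq^{-k/3}$ with $C$ independent of $k$. The symbol $\equiv$ means equality up to $O(N^{-\nu})$, for any prescribed $\nu$, when all series are truncated at a sufficiently high degree independent of $N$.

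Define the formal series $\V=\V_s$ by
\[
\log\E_s\,e^{\Tr KM}=\frac1N\Tr K^2+f\,e^TKe+\V_s(K).
\]
Then $\V_0=0$, $\V^{(2)}=-(s/N)\sum_iK_{ii}^2$, and for $k\ge3$
\[
\V^{(k)}=\frac{2^kc_k}{k!}\sum_{i<j}K_{ij}^k+\frac{c_k'}{k!}\sum_iK_{ii}^k .
\]
The cumulants $c_k=O(N^{-1}q^{2-k})$ and $c_k'=O(N^{-k/2})$ are polynomials in $s$, with $c_3'=0$ and $N^2c_4=s(\kappa+O(1))$. Hence
\begin{equation}\label{Vn}
\|\V^{(2)}\|\le C,\qquad \|\V^{(k)}\|\le C_kNq^{2-k}\quad(k\ge3).
\end{equation}
The same bounds hold for $\dot\V=\partial_s\V$. In particular $\|\V^{(k)}\|\le C_kN\min(q^{-1},q^{-k/3})$ for all $k$.

\begin{lemma}\label{L2}
If $Z$ is a derivative $D^\gamma$ of an entry of a regular function, then
\begin{equation}\label{cum}
\E_s[M_{ij}Z]\equiv\E_s\big[(Q+fee^T+\nabla\V(D))_{ij}Z\big],\qquad \partial_s\E_s[Z]\equiv\E_s[\dot\V(D)Z].
\end{equation}
For the Gaussian family the first formula is exact, with $\V=0$ and $f'$ in place of $f$.
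\end{lemma}

\begin{proof}
The second formula is a sum of contributions from the individual entries, so in both formulas we may condition on all entries but one. The resulting one-variable identities are exact when $Z$ is a polynomial in that entry, as is seen by comparing coefficients for $Z=e^{\Tr KM}$. Replace $Z$ by its Taylor polynomial of degree $k$. The entry lies in $[-2/q,2/q]$ outside an event of probability smaller than any power of $N$. So by Lemma \ref{L1} and \eqref{Vn} the error is $O(N^Cq^{-k})$, with $C$ independent of $k$. The last statement is Gaussian integration by parts.
\end{proof}

\section{Averaging over rotations}\label{S3}

\subsection{The Casimir operator}
The group $SO(N-1)$ of rotations fixing $e$ acts on polynomials by
\[
(O\cdot u)(K)=O\,u(O^TKO)\,O^T .
\]
Let $\av u$ be the Haar average. With $\Pi=\mathbb I-ee^T$, let $J_{ab}$ be the generator of this action corresponding to
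\[
\Theta_{ab}=\Pi(e_ae_b^T-e_be_a^T)\Pi .
\]
These matrices are the orthogonal projections onto $\mathfrak{so}(N-1)$ of the standard basis of $\mathfrak{so}(N)$. Therefore $\mathcal C=-\sum_{a<b}J_{ab}^2$ is the Casimir operator of $SO(N-1)$.

\begin{lemma}\label{L3}
Let $u$ be homogeneous of degree $k$, and let $N$ be large. Then
\begin{equation}\label{Jn}
\|J_{ab}u\|\le C_k\|u\|,\qquad\sum_{a<b}\|J_{ab}u\|\le C_kN\|u\|,\qquad\|\av u\|\le C_k\|u\| .
\end{equation}
If $u$ is scalar and invariant under permutations of the indices, then $\|J_{ab}u\|\le C_k\|u\|/N$. Furthermore there is a linear map $u\mapsto u'$ preserving degrees such that
\begin{equation}\label{inv}
u-\av u=\mathcal Cu',\qquad\|u'\|\le C_k\|u\|/N .
\end{equation}
\end{lemma}

\begin{proof}
A matrix monomial carries $2k+2$ indices, on each of which $J_{ab}$ acts through $\Theta_{ab}$. The first two bounds thus follow from
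\[
\sum_j|(\Theta_{ab})_{ij}|\le2(\delta_{ia}+\delta_{ib}+2/N).
\]
For permutation invariant $u$ the $\binom N2$ norms $\|J_{ab}u\|$ are equal, which gives the improved bound. We also see that $\mathcal C/N$ has bounded operator norm.

The irreducible representations that occur are labelled by partitions $\mu$ with $|\mu|\le2k+2$. On these, $\mathcal C/N$ has the eigenvalue
\[
y_\mu=N^{-1}\sum_i\mu_i(\mu_i+N-1-2i)=|\mu|+O(1/N).
\]
The polynomial $\varpi(y)=\prod_{\mu\ne\emptyset}(1-y/y_\mu)$ has bounded degree and coefficients, and $\av u=\varpi(\mathcal C/N)u$. This gives the third bound. Finally write $1-\varpi(y)=y\varpi_1(y)$ and take $u'=N^{-1}\varpi_1(\mathcal C/N)u$.
\end{proof}

\subsection{The averaged cumulant function}
Define the invariant formal series $\W=\W_s=\log\av{e^{\V_s}}$. The next result says that, on regular functions, the ensemble behaves as though $\V$ were equal to $\W$.

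\begin{proposition}\label{P4}
We have $\|\W^{(k)}\|+\|\dot\W^{(k)}\|\le C_kN\min(q^{-1},q^{-k/3})$. For an observable $F$,
\begin{equation}\label{flow0}
\partial_s\E_s[F]\equiv\E_s[\dot\W(D)F].
\end{equation}
For $X$ as in \eqref{X}, and $u$ an invariant matrix polynomial of bounded degree and polynomially bounded norm,
\begin{equation}\label{ward}
\omega_{MX}(u)\equiv\omega_X\big((Q+fee^T+\nabla\W)u+\dv u\big),
\end{equation}
where $(\dv u)_{ik}=\sum_j\partial_{ij}u_{jk}$.
\end{proposition}

\begin{proof}
Let $X$ be regular and $u$ admissible, and put $Z_u=\Tr(u(D)X)$. The equivariance of $X$ gives $Z_{O\cdot u}(M)=Z_u(O^TMO)$. Therefore
\[
Z_{J_{ab}u}=-\Tr\big([\Theta_{ab},M]\,DZ_u\big).
\]
Take the expectation and apply \eqref{cum}. The term $Q$ drops out because the entries of $D$ commute, and $fee^T$ drops out because $\Theta_{ab}e=0$. Since $J_{ab}\V=\Tr([\Theta_{ab},\nabla\V]K)$, what remains is
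\begin{equation}\label{rot}
\omega_X\big(J_{ab}u+(J_{ab}\V)u\big)\equiv0 .
\end{equation}
Apply this to $J_{ab}u'$ and sum over $a<b$. By \eqref{inv},
\[
\omega_X(u)\equiv\omega_X(\av u)+\omega_X(\mathcal Tu),\qquad\mathcal Tu=\sum_{a<b}(J_{ab}\V)\,J_{ab}u' .
\]
By Lemma \ref{L3}, the part of $\mathcal T$ coming from $\V^{(k)}$ raises the degree by $k\ge2$, and multiplies the norm by at most $C\|\V^{(k)}\|/N$. So $\mathcal T$ preserves admissibility, and iteration gives
\[
\omega_X(u)\equiv\omega_X\Big(\sum_{n\ge0}\av{\mathcal T^nu}\Big).
\]
The map $u\mapsto\av{ue^\V}$ satisfies \eqref{rot} exactly, since $\av{J_{ab}(ue^\V)}=0$. The same iteration therefore yields the identity of formal series
\begin{equation}\label{ser}
\sum_{n\ge0}\av{\mathcal T^nu}=e^{-\W}\av{ue^\V}.
\end{equation}

For $u=\dot\V$ the right side is $\dot\W$. This proves the bound on $\dot\W$, and that on $\W$ follows as $\W_0=0$. Taking $X=N^{-1}F\,\mathbb I$ and using \eqref{cum} proves \eqref{flow0}.

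For \eqref{ward}, note that $X$ commutes with $M$, and that $[v(D),M_{ij}]=(\partial_{ij}v)(D)$ for a scalar polynomial $v$. Hence
\[
\Tr\big(u(D)(XM)\big)=\Tr\big(M\,u(D)X\big)+\Tr\big((\dv u)(D)X\big).
\]
Now apply \eqref{cum} to the first term on the right. For invariant $u$ we have $e^{-\W}\av{(\nabla\V)ue^\V}=(\nabla\W)u$, so \eqref{ser} allows us to replace $\nabla\V$ by $\nabla\W$.
\end{proof}

By the first fundamental theorem of invariant theory, a scalar invariant of fixed degree is, for large $N$, a linear combination of monomials $\m$ in
\[
P_k=\Tr Q^k,\qquad B_k=e^TQ^ke\qquad(k\ge1).
\]
Its norm is comparable to its largest coefficient. To see this, associate to $\m$ the multigraph with a cycle for each factor $P_k$ and a path for each factor $B_k$. The part of $\m$ in which all summation indices are distinct has norm of order one, and the rest has norm $O(1/N)$. Different $\m$ have different multigraphs, so these leading parts have no terms in common. In particular, all coefficients of $\W$ and $\dot\W$ are $O(N/q)$.

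\begin{proposition}\label{P5}
The part of $\dot\W$ which contains no factor $B_k$ equals
\[
\frac{\kappa}{16}\big(P_2^2+2P_4\big)
\]
plus a series with coefficients $O(\kappa\varepsilon)$.
\end{proposition}

\begin{proof}
Note that $\kappa\varepsilon=N/q^3+1$. In \eqref{ser} with $u=\dot\V$, the terms with $n\ge2$ have coefficients $O(N/q^3)$. The term with $n=1$ is $\av{\V\dot\V}-\av\V\av{\dot\V}$. By \eqref{Vn} and the bound on $\mathcal T$, only its part built from two cubic terms can exceed $O(N/q^3)$. For $n=0$ only the off-diagonal parts of degrees three and four need be considered.

The part free of the $B_k$ is found by restricting to $Ke=0$. There we use the Weingarten formula \cite{CS}. It expresses the average of a monomial of degree $k$ as a sum over two pairings $\pi,\sigma$ of its $2k$ index slots. The summand is the product of the following factors:
\begin{itemize}
\item a weight $N^{-k}(\delta_{\pi\sigma}+O(1/N))$;
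\item a factor $e_i^T\Pi e_j=\delta_{ij}-1/N$ for each pair of $\pi$, where $i,j$ are the indices in that pair;
\item the product of traces of powers of $K$ determined by $\sigma$.
\end{itemize}
It follows that if $2l$ of the indices occur an odd number of times, then the average has coefficients $O(N^{-l})$.

Thus $\av{\V^{(3)}}$ and $\av{\dot\V^{(3)}}$ contribute $O(1/q)$. In $\av{\V^{(3)}\dot\V^{(3)}}$ we separate the pairs of edges which are disjoint, adjacent or equal, and obtain
\[
O\big(N^{-2}q^{-2}(N^4N^{-2}+N^3N^{-1}+N^2)\big)=O(q^{-2}).
\]
Finally, the nine pairings that respect the indices of $K_{12}^4$ give
\[
\av{K_{12}^4}=(3P_2^2+6P_4)/16+O(1/N).
\]
Multiplying by $\frac{2^4}{4!}\binom N2\dot c_4=\kappa/3+O(1)$ completes the proof.
\end{proof}

\section{Reduction to vector fields}\label{S4}

The identity \eqref{ward} converts invariant differential operators into words.

\begin{proposition}\label{P6}
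For $s\in[0,1]$,
\begin{equation}\label{flow}
\partial_s\E_s[F]=\E_s[\mathcal A_sF]+O(N^{-2}),\qquad\mathcal A_s=\frac\kappa4\big(\Lambda^2+L_{\lambda^3-2\lambda}\big)+\kappa\varepsilon\,\mathcal R_s .
\end{equation}
For the Gaussian family,
\begin{equation}\label{fflow}
\partial_{f'}\E[F]=f'^{-2}\big(\E[\mathcal R_{f'}F]+O(N^{-2})\big).
\end{equation}
Here $\mathcal R_s$ and $\mathcal R_{f'}$ are bounded combinations of words in polynomial vector fields. They are continuous in the parameter, and do not depend on $F$ or its centre.
\end{proposition}

\begin{proof}
Let $X=\psi(M)QF'$, where $\psi$ is a polynomial and $F'$ is $F$ or a word applied to $F$. Consider expressions of the two types
\[
\text{T}:\quad\E\big[\m\Tr(Q^kX)\big],\qquad\qquad\text{e}:\quad\E\big[\m\,e^TQ^kXe\big],
\]
where $\m$ is a possibly empty monomial in the $P_j$ and $B_j$, and all derivatives act on $X$. Write $[\rm T]$ and $[\rm e]$ for linear combinations of such expressions, with a bounded number of terms and bounded coefficients.

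The matrix $Q^jX$ is equivariant under the full orthogonal group. It is therefore diagonal in an eigenbasis of $M$, and so symmetric. Hence $\Tr(Q^iee^TQ^jX)=e^TQ^{i+j}Xe$, which shows that $\omega_X(\m Q^iee^TQ^j)$ is of type e.

With $P_0=N$, $B_0=1$, and sums over $i+j=k-1$, direct differentiation gives
\begin{gather*}
\nabla P_k=\frac{2k}NQ^{k-1},\qquad\nabla B_k=\frac2N\sum Q^iee^TQ^j,\\
\dv Q^k=\frac1N\sum\big(P_iQ^j+Q^{k-1}\big),\qquad\dv(ee^TQ^k)=\frac1N\sum\big(Q^iee^TQ^j+B_iQ^j\big),
\end{gather*}
and $\dv(\m u)=\m\dv u+(\nabla\m)u$. In particular $\nabla\W$ is a series in the matrices $\m Q^j$ and $\m Q^iee^TQ^j$, with coefficients $O(1/q)$.

We first eliminate type e. Take $u=\m\,ee^TQ^k$ in \eqref{ward}. As $fee^Tu=fu$, we can solve for $\omega_X(u)$ and obtain
\[
\E\big[\m\,e^TQ^kXe\big]\equiv f^{-1}[{\rm e}]+(Nf)^{-1}[{\rm T}].
\]
The last term is absent if $\m=1$ and $k=0$. After $j$ iterations the remaining terms of type e are $O(Nf^{-j})$. Consequently
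\begin{equation}\label{ered}
[{\rm e}]\equiv(Nf)^{-1}[{\rm T}],\qquad\E[e^TXe]\equiv N^{-1}f^{-2}[{\rm T}].
\end{equation}

Next take $u=\m Q^k$ in \eqref{ward}. By \eqref{ered} the term $fee^Tu$ contributes $N^{-1}[\rm T]$. The only coefficient in $\dv u$ that is not $O(1/N)$ comes from $P_0$. So
\[
\E\big[\m\Tr(Q^{k+1}X)\big]\equiv\E\big[\m\Tr(Q^k(MX))\big]-\E\big[\m\Tr(Q^{k-1}X)\big]+q^{-1}[{\rm T}],
\]
where the second term on the right is absent for $k=0$. Let $U_0=1$, $U_1=\lambda$ and $U_{k+1}=\lambda U_k-U_{k-1}$. Induction on $k$ gives
\begin{equation}\label{Tred}
\E\big[\m\Tr(Q^kX)\big]\equiv2\,\E\big[\m\,L_{U_k\psi}F'\big]+q^{-1}[{\rm T}].
\end{equation}

If $\m=1$, the first term on the right is the expectation of a word applied to $F$. If $\m$ has a factor $B_j$, it is of type e, and so equal to $q^{-1}[\rm T]$ by \eqref{ered}. Otherwise $\m$ has a factor $P_j$, and the term is of type T with a smaller total degree in $Q$. In finitely many steps we thus arrive at words, plus $q^{-1}[\rm T]$. Repeating the procedure on this remainder a bounded number of times, we conclude that
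\[
[{\rm T}]\equiv\E[\mathcal RF]
\]
for a bounded combination of words $\mathcal R$. The coefficients produced are polynomials in $s$ and $1/f$, and do not involve $F$.

Now substitute Proposition \ref{P5} into \eqref{flow0}. A monomial containing some $B_j$ has coefficient $O(N/q)$ and gives a term of type e. By \eqref{ered} it contributes words with coefficients $O(q^{-2})$. By \eqref{Tred}, up to $q^{-1}[\rm T]$ we may replace $P_2^2$ by $4\Lambda^2$ and $P_4$ by $2L_{U_3}$. As $U_3=\lambda^3-2\lambda$, this proves \eqref{flow}.

For the Gaussian family, \eqref{ward} is exact, with $\W=0$ and $f'$ in place of $f$. The only errors in \eqref{ered} are then the remainders $O(Nf'^{-j})$. Since $\partial_{f'}\E[F]=\frac N2\E[e^T(QF)e]$, the second formula in \eqref{ered} gives \eqref{fflow}.
\end{proof}

\section{The Gaussian case}\label{S5}

\subsection{Images of the limiting process}
Let $n$ be a function whose derivative is bounded below, and whose derivatives of each order are bounded above, on each compact bulk interval, uniformly for large $N$. Write $\Si^n$ for expectation when the eigenvalues are replaced by the points $n^{-1}(\xi_j/N)$.

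An observable $F$ centred at $E$ can be written as a statistic $G$, of the form \eqref{G}, of the variables $\xi=N(n(\lambda)-n(E))$. By translation invariance $\Si^n[F]=\Si[G]$. Put $\ell_k=\sum_j\xi_j^k\,\partial/\partial\xi_j$. Although $L_\psi F$ is of order one, each vector field gains a factor $1/N$ under $\Si^n$.

\begin{lemma}\label{L7}
For a word $w$ of length $k$ we have $\Si^n[wF]=O(N^{-k})$. For $k=2$,
\begin{equation}\label{two}
\Si^n[L_\psi L_\chi F]=\frac1{N^2}\Big(\hat\psi'\hat\chi'\,\Si[\ell_1^2G]-\hat\psi''\hat\chi\,\Si[\ell_1G]\Big)+O(N^{-3}),
\end{equation}
where $\hat\psi=(n'\psi)\circ n^{-1}$, $\hat\chi=(n'\chi)\circ n^{-1}$, and these are evaluated at $n(E)$.
\end{lemma}

\begin{proof}
In the variables $\xi_j$, Taylor's theorem gives $L_\psi=\sum_i\hat\psi^{(i)}\ell_i/(i!N^i)$. The remainder at any order is the corresponding power of $1/N$ times an operator preserving bounded families.

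Translation invariance gives $\Si[\ell_0G]=0$ for every $G$, and we have $[\ell_0,\ell_i]=i\ell_{i-1}$. A product $\ell_{i_1}\cdots\ell_{i_k}$ with $i_1+\dots+i_k<k$ contains a factor $\ell_0$. Commuting this factor to the left produces shorter products, which satisfy the same inequality. By induction all such products are annihilated by $\Si$, and the first claim follows. For the second, use in addition $\Si[\ell_2\ell_0G]=-2\,\Si[\ell_1G]$.
\end{proof}

\subsection{Unfolding the GOE}
For the GOE itself, a change of variables removes the whole correction of order $1/N$.

\begin{lemma}\label{L8}
Let $W'$ be the compression of $W$ to $e^\perp$, and let $n'(\lambda)=\sqrt{4-6/N-\lambda^2}/2\pi$. Then $\E F(W')=\Si^n[F]+O(N^{-2})$.
\end{lemma}

\begin{proof}
In the variable $x=\sqrt{N/2}\,\lambda$, the eigenvalues of $W'$ form the GOE of size $m=N-1$ with weight $e^{-x^2/2}$. Its $k$-point function is the Pfaffian with $2\times2$ blocks
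\[
\begin{pmatrix}\partial_yS(x,y)&S(x,y)\\-S(y,x)&\int_y^xS(t,y)\,dt-\frac12\operatorname{sgn}(x-y)\end{pmatrix};
\]
see \cite[Ch.~7]{Me}. This structure is preserved by an increasing change of variables, with $S(x,y)$ transforming as a density in $x$. The limiting process corresponds to $S(x,y)=\sin\pi(x-y)/\pi(x-y)$.

Let $\varphi_j$ be the orthonormal Hermite functions, $\varphi=\varphi_{m-1}$ and $b_j=\int\varphi_j$. Use the Christoffel--Darboux formula and the relation $\sqrt{2m}\,\varphi_m=x\varphi-\varphi'$. The classical expression for $S$ then becomes
\[
S(x,y)=\frac{\varphi(x)\varphi'(y)-\varphi'(x)\varphi(y)}{2(x-y)}+\frac12\varphi(x)\chi(y),
\]
where
\[
\chi(y)=\frac12\int\operatorname{sgn}(y-t)\,t\varphi(t)\,dt+\begin{cases}0,&m\text{ even},\\2/b_{m-1},&m\text{ odd}.\end{cases}
\]

Put $w(x)=\sqrt{2m-1-x^2}$. In the bulk, Olver's expansion \cite[\S12.10(iv)]{DLMF} gives
\[
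\varphi=\sqrt{2/(\pi w)}\,(1+a)\cos\theta,\qquad\theta'=w(1+a_1),
\]
up to a differentiable remainder of arbitrarily high order. Here $a$ and $a_1$ are $O(N^{-2})$ and vary on the scale $\sqrt N$. (The normalisation can be checked at $x=0$ by Stirling's formula.) As $\chi'=y\varphi$, integration by parts gives
\[
\chi(y)=\sqrt{2/\pi}\;y\,w(y)^{-3/2}\sin\theta(y)+c_N+O(N^{-5/4})
\]
for a constant $c_N$.

To bound $c_N$, integrate against $\zeta_N(y)=N^{-1/2}\zeta(y/\sqrt N)$, where $\zeta$ is smooth, even, of integral one and supported in $[-1,1]$. The oscillatory term contributes $O(N^{-5/4})$. If $m$ is even then $\chi$ is odd, and $\int\zeta_N\chi=0$. If $m$ is odd, the relation $\sqrt2\,\varphi_j'=\sqrt j\,\varphi_{j-1}-\sqrt{j+1}\,\varphi_{j+1}$ gives
\[
\chi=\varphi+\frac2{b_{m-1}}\Big(1-\sum_{j<m}b_j\varphi_j\Big).
\]
Expanding $\zeta_N$ in Hermite functions, we find
\[
\int\zeta_N\chi=\int\zeta_N\varphi+\frac2{b_{m-1}}\sum_{j\ge m}b_j\int\zeta_N\varphi_j .
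\]
Here $b_j\asymp j^{-1/4}$ for even $j$, and $b_j=0$ for odd $j$. Repeated integration by parts, using $\varphi_j=-\varphi_j''/(2j+1-y^2)$, shows that $\int\zeta_N\varphi_j=O(j^{-\nu})$ for $j\ge m-1$ and any $\nu$. So in both cases $c_N=O(N^{-5/4})$.

Now let $x-y=O(N^{-1/2})$, and write $\theta_\pm=\theta(x)\pm\theta(y)$. Since $w'/w=-x/w^2$, the two terms of $S$ are, up to $O(N^{-3/2})$,
\[
\frac{\sin\theta_-}{\pi(x-y)}+\frac{w'}{2\pi w}\sin\theta_+\qquad\text{and}\qquad\frac{w'}{2\pi w}\big(\sin\theta_--\sin\theta_+\big).
\]
The terms in $\theta_+$ cancel, and what is left is
\[
S(x,y)=\theta'(x)\frac{\sin\theta_-}{\pi\theta_-}+O(N^{-3/2}).
\]
Differentiating this estimate costs a factor $N^{1/2}$. In the variable $\xi=N(n(\lambda)-n(E))$, for which $d\xi=w\,dx/\pi$, all entries of the Pfaffian therefore differ from their limits by $O(N^{-2})$ on compact sets.

By Hadamard's inequality, the $k$-point functions then differ by at most $C^kk^{k/2}N^{-2}$. Inclusion--exclusion writes $F$ as a sum over $k$ of $k$-point statistics, whose test functions are supported in a fixed window and bounded by $C^k$. As $\sum_kC^kk^{k/2}/k!$ converges, the lemma follows.
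\end{proof}

\begin{proposition}\label{P9}
There is a function $n_0$, with $n_0'=\rho+O(1/N)$ locally in $C^\infty$, such that $\E_0[F]=\Si^{n_0}[F]+O(N^{-2})$.
\end{proposition}

\begin{proof}
As $f'\to\infty$, one eigenvalue of $W+f'ee^T$ tends to infinity and the others tend to those of $W'$. Integrate \eqref{fflow} from $f$ to $\infty$, and iterate. After $j$ steps the remainder is $O(Nf^{-j})$. Hence
\[
\E_0[F]=\E\big[(1+L_\psi+\mathcal R)F\big](W')+O(N^{-2}),
\]
where $\psi$ is a bounded polynomial and $\mathcal R$ is a bounded combination of words of length at least two. By Lemmas \ref{L8} and \ref{L7}, this equals $\Si^n[(1+L_\psi)F]+O(N^{-2})$.

Let $\phi$ be the flow of the vector field $\psi$ at time $1/N$. Taylor's formula and Lemma \ref{L7} give $\Si^n[F\circ\phi]=\Si^n[(1+L_\psi)F]+O(N^{-2})$. So we may take $n_0=n\circ\phi^{-1}$.
\end{proof}

\section{Functional form of the optimal correction term}\label{S6}

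\subsection{Removing the drift}
Collect the words of length one in \eqref{flow}, so that $\mathcal A_s=NL_{\psi_s}+\mathcal N_s$. Then
\begin{equation}\label{N}
\psi_s=\frac{\lambda^3-2\lambda}{4d}+O\Big(\frac\varepsilon d\Big),\qquad\mathcal N_s=\frac\kappa4\Lambda^2+\kappa\varepsilon\,\mathcal R_s,
\end{equation}
where from now on $\mathcal R_s$ denotes a bounded combination of words of length \emph{at least two}. Multiply $\psi_s$ by a cutoff equal to one on $[-2,2]$, and define $\phi_s$ by
\[
\partial_s\phi_s=\psi_s\circ\phi_s,\qquad\phi_0={\rm id}.
\]
Then $\phi_s={\rm id}+O(1/d)$ in $C^\infty$, and $\partial_s(F\circ\phi_s^{-1})=-NL_{\psi_s}(F\circ\phi_s^{-1})$. With $\tilde\E_s[F]=\E_s[F\circ\phi_s^{-1}]$, it follows from \eqref{conj} that
\[
\partial_s\tilde\E_s[F]=\tilde\E_s[\tilde{\mathcal N}_sF]+O(N^{-2}).
\]
The operator $\tilde{\mathcal N}_s$ again has the form \eqref{N}, because $1/d\le\varepsilon$.

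An approximate solution of this equation is
\[
\Omega_s[F]=\Si^{n_0}\Big[F+\int_0^s\tilde{\mathcal N}_{s'}F\,ds'\Big].
\]
Indeed, $\partial_s\Omega_s[F]-\Omega_s[\tilde{\mathcal N}_sF]$ consists of words of length at least four with coefficients $O(\kappa^2)$. By Lemma \ref{L7} it is $O(\kappa^2N^{-4})=O(N^{-2})$. Recalling Proposition \ref{P9}, we see that $\Delta_s=\tilde\E_s-\Omega_s$ satisfies
\begin{equation}\label{Del}
\Delta_0[F]=O(N^{-2}),\qquad\partial_s\Delta_s[F]=\Delta_s[\tilde{\mathcal N}_sF]+O(N^{-2}).
\end{equation}

\subsection{Stability}
The coefficients of $\tilde{\mathcal N}_s$ are large. However, its main term generates a diffusion on the group of dilations, and away from the origin this controls the rest.

\begin{proposition}\label{P10}
For bounded families centred in a compact subset of $(-2,0)\cup(0,2)$, we have $\Delta_s[F]=O(N^{-2})$ uniformly in $s\in[0,1]$.
\end{proposition}

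\begin{proof}
Suppose that $\Delta_s[F]=O(\eta)$ for all such families, where $\eta\le N$. By Lemmas \ref{L1} and \ref{L7} this is true for $\eta=N$. We show that it is then true with $\eta$ replaced by $N^{-2}+\eta\,\varepsilon\log N$. A bounded number of such steps proves the proposition.

Let $F$ be centred at $E$. For $|x|\le N^{3/4}$ put $F^x(M)=F(e^{x/N}M)$. These observables form a bounded family, with centres $E_x=e^{-x/N}E$, and $\partial_xF^x=\Lambda F^x$. On observables centred at $E_x$, the difference $L_\psi-(\psi(E_x)/E_x)\Lambda$ is $1/N$ times an operator preserving bounded families. So for a word $w$ of length $k\ge2$,
\begin{equation}\label{wF}
\Delta_s[wF^x]=c(x/N)\,\partial_x^2\Delta_s[\Lambda^{k-2}F^x]+O(\eta/N).
\end{equation}
The function $c$ is bounded together with its derivatives, since $E$ is bounded away from $0$.

Fix $t\in(0,1]$. For $s<t$ let $\tau=\kappa(t-s)/4$ and $p_\tau(x)=(4\pi\tau)^{-1/2}e^{-x^2/4\tau}$. All integrals over $x$ below are taken over $|x|\le N^{3/4}$. Since $\tau\le N$, boundary terms in integrations by parts are smaller than any power of $N$. By \eqref{Del} and the heat equation for $p_\tau$, the term $\kappa\Lambda^2/4$ cancels from the following derivative:
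\begin{equation}\label{duh}
\frac d{ds}\int p_\tau(x)\Delta_s[F^x]\,dx=\kappa\varepsilon\int p_\tau(x)\Delta_s[\mathcal R_sF^x]\,dx+O(N^{-2}).
\end{equation}
The integral on the right is $O(\eta)$ by hypothesis. It is also $O(\eta/\tau)$, as follows from \eqref{wF} and two integrations by parts, because the second derivative of $p_\tau(x)c(x/N)$ has $L^1$ norm $O(1/\tau)$.

Integrate \eqref{duh} over $0<s<t$. The integral on its left side tends to $\Delta_t[F]$ as $s\to t$, and is $O(N^{-2})$ at $s=0$. Therefore
\[
|\Delta_t[F]|\le CN^{-2}+C\eta\,\kappa\varepsilon\int_0^t\min\Big(1,\frac1{\kappa(t-s)}\Big)\,ds\le C\big(N^{-2}+\eta\,\varepsilon\log N\big).\qedhere
\]
\end{proof}

\subsection{Optimal scaling}
It remains to evaluate the approximate solution at $s=1$.

\begin{theorem}\label{T}
Let $\delta>0$ and $N^\delta\le Np\le N^{1-\delta}$. Let $\lambda_j$ be the eigenvalues of $(A+p\mathbb I)/\sqrt d$, and define $\rho_N$ and $x_j$ by \eqref{unf}. There is a function $\alpha_N(E)$ satisfying \eqref{alpha} such that, for every statistic $G$ of the form \eqref{G},
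\[
\E\,G(\{x_j\})=\Si[G]+\alpha_N(E)\,\frac{d^2}{dt^2}\,\Si\big[G(\{\xi_j/t\})\big]\Big|_{t=1}+O\Big(\frac1{N^2}\Big).
\]
Moreover
\begin{equation}\label{dens}
\rho_N(E)=\rho(E)+\frac{E^4-4E^2+2}{2\pi d\sqrt{4-E^2}}+O\Big(\frac1{d^{3/2}}+\frac1N\Big).
\end{equation}
The error terms are uniform in $p$, and in $E$ on compact subsets of $(-2,0)\cup(0,2)$.
\end{theorem}

\begin{proof}
Put $n_1=n_0\circ\phi_1^{-1}$. By \eqref{N} and Proposition \ref{P9},
\begin{equation}\label{n1}
n_1'=\rho-\frac1{4d}\big((\lambda^3-2\lambda)\rho\big)'+O\Big(\frac1{d^{3/2}}+\frac1N\Big)
\end{equation}
locally in $C^\infty$. We have $\E_1[F]=\tilde\E_1[F\circ\phi_1]$. So by Proposition \ref{P10} and \eqref{conj},
\[
\E_1[F]=\Si^{n_1}\big[(1+\mathcal N)F\big]+O(N^{-2}),
\]
with $\mathcal N$ of the form \eqref{N}.

By Lemma \ref{L7}, the words in $\mathcal N$ of length three or more contribute $O(\kappa N^{-3})=O(N^{-2})$. Those of length two are evaluated by \eqref{two}. In terms of $y_j=N(n_1(\lambda_j)-n_1(E))$, the result is
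\begin{equation}\label{pre}
\E\,G(\{y_j\})=\Si[G]+\alpha\,\Si[\ell_1^2G]+\gamma\,\Si[\ell_1G]+O(N^{-2}).
\end{equation}
Here $\alpha$ and $\gamma$ are functions of $E$, independent of $G$. They and their derivatives are $O(\kappa/N^2)=O(1/(Nd))$. The term $\kappa\Lambda^2/4$ gives the leading part of $\alpha$. Since $\hat\psi'=(n_1'\psi)'/n_1'$,
\[
\alpha=\frac\kappa{4N^2}\Big(\frac{(E\rho(E))'}{\rho(E)}\Big)^2+O\Big(\frac{\kappa\varepsilon}{N^2}\Big),
\]
and this is \eqref{alpha}.

For a linear statistic $G$ we have $\Si[\ell_1G]=-\Si[G]$ and $\Si[\ell_1^2G]=\Si[G]$. Apply \eqref{pre} to the linear statistic defining $\rho_N$. As $h$ is even, we obtain
\[
\rho_N=(1+\alpha-\gamma)\,n_1'+O(N^{-2}).
\]
Together with \eqref{n1}, this proves \eqref{dens}. It also shows that
\[
x_j=\big(1+\alpha(E)-\gamma(E)\big)y_j+O(N^{-2})
\]
whenever $y_j$ is bounded. The map $\lambda_j\mapsto x_j$ is nondecreasing, so no other eigenvalues affect $G(\{x_j\})$.

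By \eqref{pre}, the number of $y_j$ in a fixed interval has bounded moments of all orders. Taylor expansion therefore gives
\[
\E\,G(\{x_j\})=\E\,G(\{y_j\})+(\alpha-\gamma)\,\E\,(\ell_1G)(\{y_j\})+O(N^{-2}).
\]
On inserting \eqref{pre} the terms in $\gamma$ cancel, and we are left with
\[
\E\,G(\{x_j\})=\Si[G]+\alpha\,\Si[(\ell_1^2+\ell_1)G]+O(N^{-2}).
\]
Finally, $(\ell_1^2+\ell_1)G$ is the second derivative of $G(\{\xi_j/t\})$ at $t=1$.
\end{proof}

\begin{remark}
Let $R_k$ be the correlation functions of the limiting process. Taking $\Phi$ to be a polynomial shows that, when tested against products of smooth compactly supported functions, the correlation functions of $\{x_j\}$ equal
\[
R_k(x_1,\dots,x_k)+\alpha_N(E)\,\frac{\partial^2}{\partial t^2}\Big(t^kR_k(tx_1,\dots,tx_k)\Big)\Big|_{t=1}+O(N^{-2}).
\]
The correction vanishes for $k=1$. For $k=2$ it is $\alpha_N(s^2R_2(s))''$, with $s=x_1-x_2$. This is not identically zero, since $R_2(s)\sim\pi^2|s|/6$ as $s\to0$. Hence for $E^2\ne2$ the rate of convergence is exactly $1/(Nd)$.

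No further rescaling can improve it. If the $x_j$ are multiplied by a factor $1+r_N$, the one-point function has error $o(1/(Nd))$ only when $r_N=o(1/(Nd))$. In that case the correction to the two-point function survives.
\end{remark}

\begin{remark}
The $1/d$ term in \eqref{dens} is the correction to the semicircle law found by Rodgers and Bray \cite{RB}. Away from its zeros, it shows that the untuned scaling in \eqref{limit} converges no faster than $1/d$. The unfolding \eqref{unf} thus gains a full factor of $N$.
\end{remark}

\section{Concluding remarks}

Theorem \ref{T} has a simple interpretation. Up to $O(N^{-2})$, the unfolded spectrum of the graph looks like the GOE limit with a random density, of mean one and variance $2\alpha_N(E)$. The leading part of this variance is what one obtains by dilating the whole spectrum in proportion to the square root of the number of edges. Such a dilation changes the density at $E$ in proportion to $(E\rho(E))'$, which explains the exceptional energies $E=\pm\sqrt2$. At these two energies the theorem gives the better bound $O(N^{-1}d^{-3/2}+N^{-2})$. As $d$ approaches $N$, the rate $1/(Nd)$ approaches the rate $N^{-2}$ of the circular ensembles and of the optimally scaled hard edge \cite{FS,FT}.

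Three questions are left open. The first concerns $E=0$. This point is fixed by dilations, so the proof of Proposition \ref{P10} does not apply there. The second concerns statistics with sharp cutoffs, such as gap probabilities. For these our bounds on derivatives are not available, and the discreteness of the entries would have to be addressed. The third concerns smaller degrees. Each step of our expansion gains only a factor $d^{-1/2}$, which is why polynomial growth of $d$ is required. It is natural to ask if \eqref{main} remains true for bounded mean degree in the delocalised part of the spectrum, with $\alpha_N$ of order $1/N$.

\end{document}
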